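\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\nrd}{nrd}
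\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Effective Quantum Unique Ergodicity in Higher Rank]{Effective Quantum Unique Ergodicity for Hecke--Maa\ss{} Forms on Division Algebras of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Known rates of convergence in arithmetic quantum unique ergodicity come from triple product $L$-functions and Fourier expansions on $\GL_2$. We prove an unconditional rate in every rank. On a compact congruence quotient of $\SL_n(\R)/\mathrm{SO}(n)$ attached to a division algebra of degree $n$ over $\Q$, every Hecke--Maa\ss{} form of Laplacian eigenvalue $\lambda$ equidistributes in physical space and in phase space with error $O((\log\lambda)^{-1/2+\e})$. For nondegenerate spectral parameters, the error is $O((\log\lambda)^{-(n-1)/2+\e})$. The proof applies the Bourgain--Gamburd expansion method to a truncated amplifier at a succession of scales, and uses neither $L$-functions nor measure rigidity.
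\end{abstract}

\maketitle

\section{Introduction}

The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS94} predicts that all Laplacian eigenfunctions of large eigenvalue on a compact negatively curved manifold are close to equidistributed. It has a counterpart for locally symmetric spaces of higher rank. In the arithmetic cases where it is known, the next question is how quickly equidistribution takes place.

We first formulate the problem in higher rank and review the arithmetic results. We then state our theorems, which give a rate for the quotients arising from division algebras.

\subsection{Quantum Ergodicity in Higher Rank}

\subsubsection{Classical Dynamics}

Let $n\geq2$, let $G=\mathrm{PSL}_n(\R)$, and let $K$ be the image of $\mathrm{SO}(n)$. For a torsion-free cocompact lattice $\Gamma\subset G$, we give $X=\Gamma\backslash G$ and $Y=X/K$ their invariant probability measures. Phase space is $T^*Y=(X\times\pp)/K$, where $\pp$ is the space of real symmetric matrices of trace zero. For $1\leq r\leq n-1$, the Hamiltonians $\tr(\xi^{j+1})/(j+1)$ with $1\leq j\leq r$ generate the action of $\R^r$ given by
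\begin{equation}\label{eqn:flow}
\Phi_s(x,\xi)=(xe^{\zeta_\xi(s)},\xi),\qquad \zeta_\xi(s)=\sum_{j=1}^r s_j\Big(\xi^j-\frac{\tr\xi^j}{n}\Big).
\end{equation}
For $r=1$, this is the geodesic flow. By the Vandermonde determinant, $\zeta_\xi$ is injective exactly when $\xi$ has at least $r+1$ distinct eigenvalues. Since $\xi$ is conserved, the classical average of an observable $a$ is the function
\[\overline a(\xi)=\int_X a(x,\xi)\,dx.\]

\subsubsection{Quantum Dynamics}

A \emph{Maa\ss{} form} is a unit vector $\ph\in L^2(Y)$ that is an eigenfunction of all invariant differential operators. We write $\lambda$ for its Laplacian eigenvalue and $\nu=(\nu_1,\ldots,\nu_n)$ for its spectral parameter, normalized so that $\Im\nu=O(1)$ and $\lambda=|\nu|^2+O(1)$. The measure $d\mu_\ph=|\ph|^2\,dy$ has a \emph{microlocal lift} $\omega_\ph$, which is a probability measure on $T^*Y$ concentrated near $|\xi|=1$; see Section \ref{sec:lift}. QUE in physical space asserts that $\mu_\ph$ tends to $dy$ as $\lambda\to\infty$, and QUE in phase space that $\omega_\ph(a)-\omega_\ph(\overline a)$ tends to zero.

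\subsection{Quantum Unique Ergodicity for Arithmetic Quotients}

Let $D$ be a central division algebra of degree $n$ over $\Q$ with $D\otimes\R\cong M_n(\R)$. Fix a maximal order $\cO$ and an integer $q\geq3$ divisible by every prime at which $D$ ramifies. From now on,
\[\Gamma=\{\gamma\in1+q\cO:\nrd\gamma=1\},\]
which embeds in $G$ as a torsion-free cocompact lattice. Every congruence subgroup of the norm one group of $D$ contains such a group. Elements of $D$ of positive reduced norm act on $G$ by left multiplication. For each prime $p\equiv1\pmod q$, we thus have the Hecke operator
\[T_p\psi(x)=\sum_{\gamma\in\Gamma\backslash\{\gamma\in1+q\cO\,:\,\nrd\gamma=p\}}\psi(\gamma x).\]
A \emph{Hecke eigenfunction} is any unit vector $\psi\in L^2(X)$ that is an eigenfunction of all these operators, and we write $d\mu_\psi=|\psi|^2\,dx$. A \emph{Hecke--Maa\ss{} form} is a Maa\ss{} form that is a Hecke eigenfunction.

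For $n=2$, QUE for Hecke--Maa\ss{} forms is a theorem of Lindenstrauss \cite{Lin06}, completed for the modular surface by Soundararajan \cite{Sou10}. Silberman and Venkatesh \cite{SV07,SV19} proved it for division algebras of prime degree, along sequences for which $\nu/|\nu|$ stays away from the walls of the Weyl chambers. These proofs classify limit measures and give no rate.

Rates on the modular surface have come from $L$-functions. Watson \cite{Wat08} showed that subconvexity for triple product $L$-functions gives a power saving in physical space, and Bisain, Humphries, Mandelshtam, Walsh, and Wang \cite{BHMWW24} proved the corresponding implication in phase space. Very recently, Huang \cite{Hua26}, Thorner (see \cite[Section 1]{Hua26}), and Zenz \cite{Zen26} independently obtained unconditional logarithmic rates in physical space by the Holowinsky--Soundararajan method; Huang's rate is $(\log\lambda)^{-1/50}$. For $n\geq3$, there is no triple product formula, and we know of no rate for all forms in the literature, even under the generalized Riemann hypothesis.

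\subsection{Results}

All constants may depend on $D$, $\cO$, and $q$. The norm $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\begin{theorem}\label{thm:main}
Let $\ph$ be a Hecke--Maa\ss{} form on $Y$ with $\lambda\geq2$. For every Lipschitz function $f$ on $Y$ and every $\e>0$,
\[\int_Yf|\ph|^2\,dy-\int_Yf\,dy\ll_\e\|f\|_{\Lip}(\log\lambda)^{-\frac12+\e}.\]
If $|\nu_i-\nu_j|\geq\eta\sqrt\lambda$ for some $\eta>0$ and all $i\neq j$, then
\[\int_Yf|\ph|^2\,dy-\int_Yf\,dy\ll_{\e,\eta}\|f\|_{\Lip}(\log\lambda)^{-\frac{n-1}2+\e}.\]
\end{theorem}

The first bound requires no condition on $n$ or on $\nu$. Up to $\e$, it gives for each individual form the rate that Zelditch \cite{Zel94} obtained on average over eigenfunctions in negative curvature. Both bounds follow from a statement in phase space.

\begin{theorem}\label{thm:phase}
Let $1\leq r\leq n-1$, and let $\Omega\subset\pp$ be a compact set whose elements have at least $r+1$ distinct eigenvalues. For every Hecke--Maa\ss{} form $\ph$ with $\lambda\geq2$ and every Lipschitz function $a$ on $T^*Y$ supported in $X\times\Omega$,
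\[\omega_\ph(a)-\omega_\ph(\overline a)\ll_{\Omega,\e}\|a\|_{\Lip}(\log\lambda)^{-\frac r2+\e}.\]
\end{theorem}

The main step is to show that ergodic sums exhibit square root cancellation with respect to the mass of any Hecke eigenfunction. No differential equation is imposed here.

\begin{theorem}\label{thm:ergodic}
Let $\zeta:\R^r\to\pp$ be a linear map with commuting values and $c|s|\leq|\zeta(s)|\leq|s|/c$ for some $c>0$. Let $f:X\to\R$ have mean zero and $\|f\|_{\Lip}\leq1$. For every Hecke eigenfunction $\psi$, every power of two $t$, and all $A,\e>0$,
\[\mu_\psi\bigg\{x\in X:\bigg|\sum_{s\in\Z^r\cap[0,t)^r}f(xe^{\zeta(s)})\bigg|>t^{\frac r2+\e}\bigg\}\ll_{A,c,\e}t^{-A}.\]
\end{theorem}

\begin{remark}
The word \emph{effective} refers to the explicit rate; we do not compute the implied constants. The method does not yield a power saving in $\lambda$, since it averages only over times of order $\log\lambda$. It also does not cover $\SL_n(\Z)$, for which Lemma \ref{lem:subgroups} fails.
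\end{remark}

\section{Proof Outline}

The measure $\omega_\ph$ is an average of masses of Hecke eigenfunctions, and it is almost invariant under \eqref{eqn:flow} for times up to a small multiple of $\log\lambda$. This reduces everything to Theorem \ref{thm:ergodic}.

As in the entropy bounds of \cite{BL03,SV19}, we bound $\mu_\psi(E)$ by the norm of an amplifier $\cA$ restricted to $E$. Those papers estimate this norm by counting Hecke returns to a thin tube. The sets relevant to us have nearly full dimension, so a direct count is of no use. We instead lower the norm in a bounded number of steps.

\begin{itemize}
\item We show that powers of $\cA$ put little weight on proper subgroups (Section \ref{sec:count}).
\item Suppose that $\cA$ has been restricted to a set defined at some scale, and that its norm $N$ is still too large. By the previous step, the walk generated by the restricted operator, normalized by $N$, escapes from subgroups. The method of Bourgain and Gamburd \cite{BG08} then shows that the operator is much smaller than $N$ on functions oscillating at much finer scales (Section \ref{sec:gap}).
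\item A function supported on a set that is sparse in all very small balls oscillates at fine scales. Restricting further to such a set therefore lowers the norm. Hence an intersection of sufficiently many sparse sets at separated scales has small mass (Section \ref{sec:sparse}).
\item A large ergodic sum has large partial sums over several windows of time at rapidly increasing distances from one base time. By multiple mixing, these windows define sparse sets at separated scales (Section \ref{sec:sums}).
\end{itemize}

The second step is related to the restricted spectral gaps of Bourgain and Yehudayoff \cite{BY13} and of Boutonnet, Ioana, and Salehi Golsefidy \cite{BISG17}. The point here is that the gain is relative to the norm of an arbitrary truncation, and so can be iterated.

\section{Preliminaries}

\subsection{Notation}

Put $d=\dim G=n^2-1$. We use the left-invariant Riemannian metric on $G$ given by $\tr(Z_1Z_2^{\mathsf T})$, and the induced metric on $X$. We write $B_\rho$ for the open ball of radius $\rho$ about $1\in G$, and $E^{(\rho)}$ for the $\rho$-neighbourhood of a set $E$. Haar measure and cardinality are both denoted by $|\cdot|$. Unmarked norms of functions and operators are $L^2$-norms, and $\|\cdot\|_{(\pm1)}$ are the $L^2$-Sobolev norms of order $\pm1$. The letter $C$ denotes a constant that may change from line to line.

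\subsection{Amplifiers}

Let $P$ be large, and let $\cP$ be a set of primes $p\equiv1\pmod q$ in $[P,2P]$. Let $\Delta$ be the group of units of $\cO[1/p:p\in\cP]$ that have positive reduced norm and are congruent to $1$ modulo $q$. With $K_p=\GL_n(\Z_p)$, strong approximation gives
\[\Gamma\backslash\Delta\cong\prod_{p\in\cP}K_p\backslash\GL_n(\Q_p).\]
An element $W$ of the tensor product of the local spherical Hecke algebras acts by
\[W\psi(x)=\sum_{\gamma\in\Gamma\backslash\Delta}W(\gamma)\psi(\gamma x).\]
This is a $*$-representation of a commutative algebra. The operator $T_p$ corresponds to the indicator function of $K_p\,\mathrm{diag}(p,1,\ldots,1)K_p$. With $d_p=1+p+\cdots+p^{n-1}$, the operator $T_p'=T_p^*T_p-d_p$ corresponds to that of $K_p\,\mathrm{diag}(p,1,\ldots,1,p^{-1})K_p$.

Let $\|W\|_{\reg}$ be the norm of a local Hecke operator on $L^2(\GL_n(\Q_p))$, and let $\Xi\leq1$ be the Harish-Chandra function. The Satake isomorphism and the spherical Plancherel formula \cite{Mac71} give
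\begin{equation}\label{eqn:tempered}
\|T_p\|_{\reg}=np^{\frac{n-1}2},\qquad|W(g)|\leq\|W\|_{\reg}\,\Xi(g).
\end{equation}
An \emph{amplifier of length $P$ and type $\tau\in\{1,2\}$} is an operator
\[\cA=U^*U,\qquad U=\sum_{p\in\cP}U_p,\qquad U_p=\begin{cases}P^{-\frac{n-1}2}T_p&\text{if }\tau=1,\\P^{-(n-1)}T_p'&\text{if }\tau=2.\end{cases}\]
The function $U_p$ takes only the values $0$ and $P^{-\tau(n-1)/2}$, it vanishes on $K_p$, and $\|U_p\|_{\reg}\ll1$. On $L^2(X)$, we have the trivial bound $\|\cA\|\ll P^{2n}$. The following is a version of the amplification inequality of Iwaniec and Sarnak \cite{IS95}.

\begin{lemma}\label{lem:amp}
For each Hecke eigenfunction $\psi$ and large $P$, there is an amplifier $\cA$ of length $P$ such that
\[\mu_\psi(E)\ll P^{-2}(\log P)^2\|w\cA w\|\]
for every measurable $E\subset X$ and every measurable function $w$ with $1_E\leq w\leq1$.
\end{lemma}

\begin{proof}
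If $T_p\psi=t_p\psi$, then $T_p'\psi=(|t_p|^2-d_p)\psi$. Thus for each $p$, one of the two choices of $U_p$ has eigenvalue $\gg1$ in absolute value. Choose the type that works for at least half of the available primes, and let $\cP$ consist of those primes. Then
\[\frac P{\log P}\mu_\psi(E)\ll\sum_{p\in\cP}|\langle U_p\psi,1_E\psi\rangle|\leq\langle|\psi|,U^*(1_E|\psi|)\rangle\leq\|1_E\cA1_E\|^{\frac12}\mu_\psi(E)^{\frac12}.\]
Since $1_Ew=1_E$, we have $\|1_E\cA1_E\|\leq\|w\cA w\|$.
\end{proof}

\subsection{The Microlocal Lift}\label{sec:lift}

Let $\ph$ be a Hecke--Maa\ss{} form, and put $h=\lambda^{-1/2}$ and $b=\dim\pp$. Fix a real radial function $\chi\in C_c^\infty(\pp)$ with $\|\chi\|=1$, and set $\chi_h(Z)=h^{-b/4}\chi(Z/\sqrt h)$. Define
\begin{equation}\label{eqn:lift}
\ph_\xi(x)=(2\pi h)^{-\frac b2}\int_\pp\chi_h(Z)e^{-i\langle\xi,Z\rangle/h}\ph(xe^Z)\,dZ,\qquad d\omega_\ph=|\ph_\xi(x)|^2\,dx\,d\xi.
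\end{equation}
Hecke operators commute with right translations, so each $\ph_\xi$ is a scalar multiple of a Hecke eigenfunction. By Plancherel's theorem, $\int|\ph_\xi(x)|^2\,d\xi=\int\chi_h(Z)^2|\ph(xe^Z)|^2\,dZ$. Hence $\omega_\ph$ is a $K$-invariant probability measure on $X\times\pp$, and for functions $f$ on $Y$,
\begin{equation}\label{eqn:marginal}
\omega_\ph(f)=\mu_\ph(f)+O(\sqrt h\|f\|_{\Lip}).
\end{equation}

We use the standard semiclassical calculus \cite[Chapter 14]{Zwo12}; see \cite{AS13} for its form on locally symmetric spaces. Each real homogeneous $K$-invariant polynomial $\mathsf p$ on $\pp$ is the principal symbol of a self-adjoint invariant semiclassical differential operator $\mathsf D_{\mathsf p}$. By the Harish-Chandra isomorphism, its eigenvalue on $\ph$ is $\mathsf p(h\nu)+O(h)$.

\begin{lemma}\label{lem:lift}
Given a compact set $\Omega\subset\pp$, there are $k$ and $c>0$ such that, for functions $a$ on $T^*Y$ supported in $X\times\Omega$ and $|s|\leq c\log(1/h)$,
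\begin{align}
\label{eqn:Op}\omega_\ph(a)&=\langle\Op_h(a)\ph,\ph\rangle+O_\Omega(\sqrt h\|a\|_{C^k}),\\
\label{eqn:invariance}\omega_\ph(a\circ\Phi_s)&=\omega_\ph(a)+O_\Omega(h^c\|a\|_{\Lip}).
\end{align}
\end{lemma}

\begin{proof}
Put $\check a(x,V)=(2\pi)^{-b}\int a(x,\xi)e^{-i\langle\xi,V\rangle}\,d\xi$. This function and its first derivatives are $O(\|a\|_{C^k}(1+|V|)^{-b-2})$, and
\[\omega_\ph(a)=h^{-b}\iiint\chi_h(Z)\chi_h(Z')\,\check a\Big(x,\frac{Z-Z'}h\Big)\ph(xe^Z)\overline{\ph(xe^{Z'})}\,dZ\,dZ'\,dx.\]
Set $y=xe^{Z'}$, and define $V\in\pp$ by $e^{-Z'}e^Z\in e^{hV}K$. Then $(Z-Z')/h=V+O(\sqrt h|V|)$ and $dZ=h^b(1+O(\sqrt h))\,dV$. We replace the value of $\check a$ by $\check a(y,V)$, and $\chi_h(Z)$ by $\chi_h(Z')$; the latter two differ by $O(h^{-b/4}\sqrt h|V|)$. Since $\int|\ph(ye^{hV})\ph(y)|\,dy\leq1$, the total error is $O(\sqrt h\|a\|_{C^k})$. What remains is
\[\iint\check a(y,V)\ph(ye^{hV})\overline{\ph(y)}\,dV\,dy.\]
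This is $\langle\Op_h(a)\ph,\ph\rangle$ for the quantization defined by the exponential map, which proves \eqref{eqn:Op}.

We have $\langle[\mathsf D_{\mathsf p},\Op_h(a)]\ph,\ph\rangle=0$. After increasing $k$, the commutator formula and \eqref{eqn:Op} give $\omega_\ph(\{\mathsf p,a\})\ll\sqrt h\|a\|_{C^k}$. Integrating along the flow yields
\[\omega_\ph(a\circ\Phi_s)-\omega_\ph(a)\ll\sqrt h\,e^{C|s|}\|a\|_{C^k}.\]
Smoothing a Lipschitz function at scale $h^{1/(4k)}$ now proves \eqref{eqn:invariance}.
\end{proof}

\section{Relevant Tools for Computation}

\subsection{Expansion}

We need the following form of the Bourgain--Gamburd method. It is deduced from published results in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:BG}
Given $\kappa>0$ and a compact set $\Omega\subset G$, there is $\e_0\in(0,\frac12)$ such that the following holds for all small $\delta>0$. Let $\sigma$ be a positive measure on $\Omega$ satisfying
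\begin{equation}\label{eqn:nonconc}
\sigma((gH)^{(\rho)})\leq\delta^{-\e_0}\rho^\kappa
\end{equation}
for all $g\in G$, all $\rho\in[\delta,1]$, and all proper closed connected subgroups $H$, including the trivial one. Let $F$ be supported in $\Omega$, with $\|F\|\leq1$, $\|F\|_{(1)}\leq\delta^{-2/3}$, and $\|F\|_{(-1)}\leq\delta^{1/3}$. Then
\[\Big\|\int_GF(\gamma\,\cdot)\,d\sigma(\gamma)\Big\|\leq\delta^{\e_0}.\]
\end{lemma}

\subsection{Multiple Mixing}

The action of $G$ on $X$ has a spectral gap, so it is exponentially mixing of all orders by Bj\"orklund, Einsiedler, and Gorodnik \cite[Theorem 1.1]{BEG20}. In particular, there is $c_k>0$ such that for commuting $Z_0,\ldots,Z_k\in\pp$,
\begin{equation}\label{eqn:BEG}
\int_X\prod_iF_i(xe^{Z_i})\,dx=\prod_i\int_XF_i\,dx+O_k\Big(e^{-c_k\min_{i\neq j}|Z_i-Z_j|}\prod_i\|F_i\|_{\Lip}\Big).
\end{equation}
Their theorem is stated with Sobolev norms, and smoothing gives this version with a smaller exponent. The clustering argument of \cite{BG20} lets us separate one factor from the rest.

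\begin{lemma}\label{lem:decouple}
For each $k$, there is $C(k)$ such that if $B\geq2$, $\|F_i\|_{\Lip}\leq B$ for all $i$, and $|Z_i-Z_0|\geq C(k)\log B$ for all $i\geq1$, then
\[\int_X\prod_{i=0}^kF_i(xe^{Z_i})\,dx=\int_XF_0\,dx\int_X\prod_{i=1}^kF_i(xe^{Z_i})\,dx+O_k(B^{-1}).\]
\end{lemma}

\begin{proof}
Let $Q\geq2$ be large in terms of $k$. For some $u=Q^j\log B$ with $0\leq j\leq(k+1)^2$, none of the distances between the $Z_i$ lies in $(u,Qu]$. Being at distance at most $u$ is then an equivalence relation, and $Z_0$ is alone in its class if $C(k)$ is large. The product over one class is a translate of a function of Lipschitz norm $e^{O_k(u)}$. Apply \eqref{eqn:BEG} to these products, once with $F_0$ and once without it. The errors are $\ll_k e^{O_k(u)-cQu}$ with $c=\min_{j\leq k}c_j$, and this is at most $B^{-1}$.
\end{proof}

\subsection{Subgroups of Division Algebras}

For a cocharacter $\varpi$ acting on a vector space $V$, let $|\varpi|_V$ be the sum of the absolute values of its weights, with multiplicity.

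\begin{lemma}\label{lem:subgroups}
Let $\bH$ be a proper algebraic $\Q$-subgroup of $\GL_1(D)$ containing the centre, and let $\hh\subset D$ be its Lie algebra. Then $\bH^\circ$ is reductive, $\dim\bH\leq n^2/2$, and $|\varpi|_\hh\leq\frac12|\varpi|_{\gl_n}$ for every cocharacter $\varpi$ of $\bH$ over any extension field.
\end{lemma}

\begin{proof}
The unipotent radical is trivial because $D$ has no nonzero nilpotent elements. We claim that over $\overline\Q$, the algebra $\hh$ is contained in a conjugate of
\[\gl_u\oplus\cdots\oplus\gl_u\ \ (v\geq2\text{ blocks}),\qquad\text{or}\qquad\gl_u\otimes1+1\otimes\gl_v\ \ (u,v\geq2),\]
where $uv=n$.

If $\hh$ generates a proper associative subalgebra of $D$, then it centralizes a subfield $E\neq\Q$ by the double centralizer theorem. This gives the first case, with $v=[E:\Q]$. Otherwise, the derived group $\mathbf S$ of $\bH^\circ$ acts irreducibly on $\overline\Q^n$. If $\mathbf S$ is not absolutely almost simple, we obtain the second case.

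Suppose that $\mathbf S$ is absolutely almost simple. Then $D$ is a Tits algebra of $\mathbf S$, so its order in the Brauer group divides the order of the centre of the simply connected cover \cite[Section 27.A]{KMRT98}. In every Dynkin type, the order of this centre is at most $\operatorname{rank}\mathbf S+1$. By the Albert--Brauer--Hasse--Noether theorem, $D$ has order $n$. Thus $\mathbf S$ contains a maximal torus of $\SL_n$. Being irreducible, it equals $\SL_n$, contrary to assumption. This proves the claim.

Both algebras in the claim have dimension at most $n^2/2$. In the second, the multiplicity of each nonzero weight is at most half of its multiplicity in $\gl_n$. For the first, it suffices to sum the inequality
\[\sum_{i,j\leq u}|x_i-x_j|+\sum_{i,j\leq u}|y_i-y_j|\leq2\sum_{i,j\leq u}|x_i-y_j|\]
over pairs of blocks. This holds because the right side minus the left is $2\int_\R(\#\{i:x_i<z\}-\#\{i:y_i<z\})^2\,dz$.
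\end{proof}

The last inequality in the lemma is the temperedness condition of Benoist and Kobayashi \cite{BK15}. The power trick of Cowling, Haagerup, and Howe \cite{CHH88} turns it into a bound that is uniform in $\bH$ and $p$.

\begin{lemma}\label{lem:local}
For $\bH$ as above, $p\nmid q$, and every spherical Hecke operator $W$ at $p$,
\[\Big|\sum_{g\in K_p\backslash K_p\bH(\Q_p)}W(g)\Big|\leq\|W\|_{\reg}.\]
\end{lemma}

\begin{proof}
Write $\Sigma(W)$ for the sum and $H=\bH(\Q_p)$, which is unimodular. Then $\Sigma(W)=\langle Wv,v\rangle$, where $v$ is the normalized indicator function of $K_pH$ in $L^2(\GL_n(\Q_p)/H)$. By the spectral theorem and \eqref{eqn:tempered}, for every $k\geq1$,
\[|\Sigma(W)|^{2k}\leq\Sigma((W^*W)^k)\ll_{H}\|W\|_{\reg}^{2k}\int_{H\cap\operatorname{supp}(W^*W)^k}\Xi(g)\,dg.\]
We use the Cartan decomposition of $H$. The piece indexed by a cocharacter $\varpi$ has volume $\ll_Hp^{|\varpi|_\hh/2}$. On this piece, $\Xi$ is at most $p^{-|\varpi|_{\gl_n}/4}$ times a polynomial in the length of $\varpi$ \cite{Mac71}. Only cocharacters of length $O_{H,W}(k)$ contribute, so Lemma \ref{lem:subgroups} shows that the integral grows at most polynomially in $k$. Take $2k$-th roots and let $k\to\infty$.
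\end{proof}

\section{Subgroup Computation}\label{sec:count}

Fix $\theta=1/(20n^2)$ and a compact set $\Omega\subset G$. In this section, $P$ is large in terms of $\Omega$, and $\cA$ is any amplifier of length $P$. We write $\Delta_\Omega$ for the set of elements of $\Delta$ whose image lies in $\Omega$.

For $\gamma\in\Delta$, let $\hgt(\gamma)$ be the product over $p\in\cP$ of the largest $p$-adic absolute value of a minor of $\gamma\in\GL_n(\Q_p)$, including the empty minor $1$. This positive integer is submultiplicative by the Cauchy--Binet formula. Hence, if $\cA$ has type $\tau$,
\begin{equation}\label{eqn:height}
\cA^m(\gamma)\neq0\quad\Longrightarrow\quad\hgt(\gamma),\ \hgt(\gamma^{-1})\leq(2P)^{\tau m}.
\end{equation}

Let $D_0$ be the space of elements of $D$ of trace zero. For a proper unital $\Q$-subalgebra $\cB\subset\operatorname{End}(D_0)$, let $\bH_\cB$ be the algebraic subgroup of $\GL_1(D)$ defined by $\Ad g\in\cB$. It contains the centre, is proper by Burnside's theorem, and is defined by equations of bounded degree.

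\begin{lemma}\label{lem:count}
Uniformly in $\cB$ and $1\leq m\leq P^\theta$,
\[\sum_{\gamma\in\Delta_\Omega\cap\bH_\cB(\Q)}\cA^m(\gamma)\leq P^{(2-4\theta)m}.\]
\end{lemma}

\begin{proof}
Expand $\cA^m$ as a sum of words $U_{p_1}^*U_{p_2}\cdots U_{p_{2m-1}}^*U_{p_{2m}}$. For each word, let $s$ be the number of positions whose prime occurs more than once.

Consider first the words with $s>m/n^2$. Each involves at most $2m-s/2$ distinct primes, so there are at most $(2m)^{2m}P^{(2-10\theta)m}$ of them. The map $\Delta_\Omega\to\Gamma\backslash\Delta$ has fibres of bounded size. The contribution of one word is therefore bounded by a constant times a product of local sums, which is at most $C^m$ by Lemma \ref{lem:local}. These words contribute at most $(Cm)^{2m}P^{(2-10\theta)m}$.

For the remaining words, we count the possible elements $\gamma$. Let $\gamma\neq\gamma'$ lie in the support of $\cA^m$. Expanding $\det(\gamma-\gamma')$ in products of minors shows that $\hgt(\gamma)\hgt(\gamma')\nrd(\gamma-\gamma')$ is an integer. It is nonzero because $D$ is a division algebra. By \eqref{eqn:height}, the distance between $\gamma$ and $\gamma'$ in $M_n(\R)$ is thus at least $(2P)^{-2\tau m/n}$.

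A semialgebraic set of bounded complexity and dimension at most $u$ contains $O((R/\rho)^u)$ points that are $\rho$-separated in a ball of radius $R\geq\rho$ \cite[Chapter 5]{YC04}. If $\tau=1$, our elements lie in a ball of radius $O(2^m)$ and in $\bH_\cB(\R)$, which has dimension at most $n^2/2$. Their number is at most $C^mP^{nm}$. If $\tau=2$, they also have reduced norm $1$, which lowers the dimension by one. Their number is then at most $C^mP^{(2n-4/n)m}$. In both cases, the number is at most
\begin{equation}\label{eqn:number}
C^mP^{\tau(n-1)m}P^{(2-2/n)m}.
\end{equation}

Now fix $\gamma$. By \eqref{eqn:tempered}, the value of a word at $\gamma$ is at most
\[C^mP^{-\tau(n-1)(2m-s)/2}\leq C^mP^{-\tau(n-1)m+(n-1)s}.\]
If this value is nonzero, each prime occurring once in the word is among the at most $2m$ primes for which $\gamma\notin K_p$. There are thus at most $(Cm)^{2m}P^{m/n^2}$ such words with $s\leq m/n^2$. Multiplying these bounds by \eqref{eqn:number}, we find that the remaining words contribute at most $(Cm)^{2m}P^{(2-1/n)m}$. Since $1/n\geq10\theta$ and $(Cm)^{2m}\leq P^{3\theta m}$, the lemma follows.
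\end{proof}

We pass to neighbourhoods of real subgroups by a Diophantine argument similar to those in \cite[Section 4]{SV19}.

\begin{theorem}\label{thm:escape}
There is $C_1\geq1$ such that for $1\leq m\leq P^\theta$, $\rho\leq P^{-C_1m}$, and every proper closed connected subgroup $H\subset G$,
\[\sum_{\substack{\gamma\in\Delta_\Omega\\\dist(\gamma,H)\leq\rho}}\cA^m(\gamma)\leq P^{(2-4\theta)m}.\]
\end{theorem}

\begin{proof}
The group $\Ad H$ preserves a nonzero proper subspace of $D_0\otimes\R$: its Lie algebra, or any line if $H$ is trivial. Consider the products of at most $d^2$ matrices $\Ad\gamma$ with $\gamma$ contributing to the sum, including the empty product. They are bounded and lie within $O(\rho)$ of the algebra of endomorphisms preserving this subspace. Any $d^2$ of them, viewed as vectors in $\operatorname{End}(D_0)$, therefore have determinant $O(\rho)$.

In a basis of $\cO\cap D_0$, the matrix $\hgt(\gamma)\hgt(\gamma^{-1})\Ad\gamma$ is integral. By \eqref{eqn:height}, the determinant is rational with denominator at most $(2P)^{4md^4}$, so it vanishes if $C_1$ is large. These products span the algebra $\cB$ generated by the $\Ad\gamma$. Thus $\cB$ is proper, and Lemma \ref{lem:count} applies.
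\end{proof}

\section{High Frequency Computation}\label{sec:gap}

By the \emph{frequencies} of a function on $X$, we mean the square roots of the eigenvalues in its expansion for the Laplace--Beltrami operator of $X$.

\begin{theorem}\label{thm:gap}
There are $C_2\geq1$ and $\e_0\in(0,\frac12)$ such that the following holds for large $P$. Let $\cA$ be an amplifier of length $P$. Let $w:X\to(0,1]$ be such that $\log w$ has Lipschitz constant at most $L$, where $L\geq P$. Put
\[N=\max\{\|w\cA w\|,P^{2-2\theta}\},\qquad\cT=N^{-1}w\cA w.\]
If $L^{C_2}\leq R\leq\exp(3P^\theta)$ and $u\in L^2(X)$ has frequencies in $[R,R^2]$, then $\|\cT u\|\leq P^{-\e_0}\|u\|$.
\end{theorem}

\begin{proof}
Assume that $\|u\|=1$. Put $\delta=R^{-3}$ and $m=\lfloor\log(1/\delta)/\log P\rfloor$, so that $1\leq m\leq P^\theta$. For $0\leq l\leq m$ and $x\in G$, write
\[\cT^lu(x)=\sum_{\gamma\in\Gamma\backslash\Delta}k_l(x,\gamma)u(\gamma x),\qquad0\leq k_l(x,\gamma)\leq N^{-l}\cA^l(\gamma).\]
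The function $k_l(\cdot,\gamma)$ is a nonnegative combination of products of $2l$ left translates of $w$. Left translations are isometries and $2l\leq L$, so
\begin{equation}\label{eqn:logLip}
k_l(x,\gamma)\leq e^{L^2\dist(x,y)}k_l(y,\gamma).
\end{equation}
The same inequality holds for the function $\cT^l1$. As $\|\cT^l1\|\leq1$, integration over a ball of radius $L^{-2}$ gives
\begin{equation}\label{eqn:mass}
\sum_{\gamma\in\Gamma\backslash\Delta}k_l(x,\gamma)\ll L^d.
\end{equation}

Fix a bounded Borel set $\cF\subset G$ of representatives for $\Gamma\backslash G$. For $x\in\cF$, let $\sigma_x^l$ be the measure on $G$ that places mass $k_l(x,\gamma)$ at the image of each $\gamma\in\Delta$ with $\gamma x\in\cF$. Each coset in $\Gamma\backslash\Delta$ contains exactly one such $\gamma$, and these measures are supported in a fixed compact set.

\emph{Escape from subgroups.} We verify \eqref{eqn:nonconc} for $\sigma_x^m$. Given $\rho\in[\delta,1]$, put
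\[l=\Big\lfloor\frac{\log(1/\rho)}{3C_1\log P}\Big\rfloor,\]
so that $2l\leq m$. Let $S$ be the $O(\rho)$-neighbourhood of a left coset of a proper closed connected subgroup $H$, and let $y\in\cF$. If $\gamma$ and $\gamma'$ contribute to $\sigma_y^l(S)$, then $\gamma^{-1}\gamma'$ has bounded image within $O(\rho)$ of $H$. Since $\cA$ is self-adjoint,
\[\sum_{\gamma\in\Gamma\backslash\Delta}\cA^l(\gamma)\cA^l(\gamma\gamma_0)=\cA^{2l}(\gamma_0).\]
For $l\geq1$, Theorem \ref{thm:escape} therefore gives $\sigma_y^l(S)^2\leq N^{-2l}P^{2l(2-4\theta)}$. Hence
\[\sigma_y^l(S)\leq P^{-2\theta l}\leq P\rho^\kappa,\qquad\kappa=\frac{2\theta}{3C_1},\]
and this is trivially true for $l=0$. Splitting a path after its first $m-l$ steps, we have
\[\sigma_x^m((gH)^{(\rho)})=\int_G\sigma_{\gamma x}^l\big((gH)^{(\rho)}\gamma^{-1}\big)\,d\sigma_x^{m-l}(\gamma).\]
The set in the integrand lies within $O(\rho)$ of a left coset of $\gamma H\gamma^{-1}$. By \eqref{eqn:mass}, the integral is $O(L^{d+1}\rho^\kappa)$. Take $\e_0$ from Lemma \ref{lem:BG} for this $\kappa$ and a sufficiently large fixed compact set. Then \eqref{eqn:nonconc} holds once $C_2$ is large.

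\emph{Comparison with a convolution.} Let $F$ be the lift of $u$ to $G$ multiplied by a fixed smooth cutoff equal to $1$ on $\cF^{(1)}$. Then $\|F\|\ll1$, $\|F\|_{(1)}\ll R^2$, and $\|F\|_{(-1)}\ll R^{-1}$, so Lemma \ref{lem:BG} applies to a constant multiple of $F$.

Cover $\cF$ by $O(\rho_0^{-d})$ balls of radius $\rho_0=\delta^{\e_0/d}$ with centres in $\cF$. For $C_2$ large, $L^2\rho_0\leq\rho_0^{1/2}$. On the ball with centre $y$, the inequality \eqref{eqn:logLip} gives
\[\cT^mu(x)=\int_GF(\gamma x)\,d\sigma_y^m(\gamma)+O\big(\rho_0^{1/2}\,\cT^m|u|(x)\big).\]
Assign each point of $\cF$ to one of the balls. Using Lemma \ref{lem:BG} on each ball and $\|\cT\|\leq1$ for the error, we obtain
\[\|\cT^mu\|\ll\rho_0^{-d/2}\delta^{\e_0}+\rho_0^{1/2}\ll\delta^{\e_0/(2d)}.\]
Since $\cT$ is self-adjoint, Jensen's inequality gives $\|\cT u\|^m\leq\|\cT^mu\|$. As $\delta\leq P^{-m}$, the theorem follows upon replacing $\e_0$ by $\e_0/(3d)$.
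\end{proof}

\section{Sparse Set Computation}\label{sec:sparse}

We now iterate Theorem \ref{thm:gap}. Put $M=\lceil4n/\e_0\rceil$ and $C_0=6C_2$.

\begin{theorem}\label{thm:sparse}
Let $P$ be large, and let $P^{-1}=\delta_0\geq\delta_1\geq\cdots\geq\delta_M\geq\exp(-P^\theta)$. Put $\rho_i=\delta_{i-1}^{C_0}$. Suppose that $E_1,\ldots,E_M\subset X$ are closed sets such that, for all $i$ and all $x\in X$,
\begin{equation}\label{eqn:sparse}
|\{g\in B_{\rho_i}:xg\in E_i^{(\delta_i)}\}|\leq P^{-1}|B_{\rho_i}|.
\end{equation}
Then $\mu_\psi(E_1\cap\cdots\cap E_M)\leq P^{-\theta}$ for every Hecke eigenfunction $\psi$.
\end{theorem}

\begin{proof}
We may assume that the sets are nonempty. Take $\cA$ from Lemma \ref{lem:amp}, and for $0\leq i\leq M$ define
\[w_i(x)=\exp\Big(-\sum_{j=1}^i\delta_j^{-2}\dist(x,E_j)\Big),\qquad N_i=\|w_i\cA w_i\|.\]
The Lipschitz constant of $\log w_i$ is at most $L_i=M\delta_i^{-2}$. We claim that
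\begin{equation}\label{eqn:step}
N_i\leq P^{-\e_0/2}\max\{N_{i-1},P^{2-2\theta}\}\qquad(1\leq i\leq M).
\end{equation}
Since $N_0\ll P^{2n}$, this implies $N_M\leq P^{2-2\theta}$, and the theorem follows from Lemma \ref{lem:amp}.

The operator $w_i\cA w_i$ is positive semidefinite and has a nonnegative kernel. Thus there is a unit vector $v_0\geq0$ with $\langle w_i\cA w_iv_0,v_0\rangle\geq N_i/2$. Choose a smooth function $\beta\geq0$ supported in $B_{1/L_i}$ with $\|\beta\|=1$ and $\|\nabla\beta\|\ll L_i$, and put
\[v(x)=\Big(\int_Gv_0(xg)^2\beta(g)^2\,dg\Big)^{\frac12}.\]
Then $\|v\|=1$. Writing $v(x)$ as the $L^2$-norm of $z\mapsto v_0(z)\beta(x^{-1}z)$, we also see that $\|\nabla v\|\ll L_i$. By the Cauchy--Schwarz inequality,
\[v(x)v(\gamma x)\geq\int_Gv_0(xg)v_0(\gamma xg)\beta(g)^2\,dg.\]
Since $w_i(xg)\asymp w_i(x)$ on the support of $\beta$, it follows that $\langle w_i\cA w_iv,v\rangle\gg N_i$.

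Put $u=vw_i/w_{i-1}$, and let $N$ and $\cT$ be as in Theorem \ref{thm:gap} for the weight $w_{i-1}$. Then
\[N_i\ll N\|\cT u\|,\qquad\|u\|\leq1,\qquad\|\nabla u\|\ll L_i.\]
Moreover, the norm of $u$ outside $E_i^{(\delta_i)}$ is at most $e^{-P}$. We split $u$ into three ranges of frequencies, with $R_0=\rho_i^{-1/2}$.

Let $z$ be a unit vector with frequencies below $R_0$, and let $\tilde z(x)$ be its average over $xB_{\rho_i}$. Then $\|z-\tilde z\|\ll\rho_iR_0\leq P^{-1/2}$. By the Cauchy--Schwarz inequality and \eqref{eqn:sparse}, the norm of $\tilde z$ on $E_i^{(\delta_i)}$ is at most $P^{-1/2}$. Hence $\langle u,z\rangle\ll P^{-1/2}$, and the part of $u$ with frequencies below $R_0$ has norm $O(P^{-1/2})$.

The part with frequencies above $\delta_i^{-3}$ has norm $O(L_i\delta_i^3)=O(P^{-1})$.

The remaining frequencies are covered by $O(\log P)$ intervals $[R,R^2)$ with $R_0\leq R\leq\delta_i^{-3}$. Theorem \ref{thm:gap} applies to each, since $R_0=\delta_{i-1}^{-3C_2}\geq L_{i-1}^{C_2}$. Altogether, $\|\cT u\|\ll P^{-1/2}+P^{-\e_0}\log P$, which proves \eqref{eqn:step}.
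\end{proof}

\section{Ergodic Sum Computation}\label{sec:sums}

In this section, cubes are subsets of $\Z^r$. The concentric dilate of a cube $I$ by an odd factor $k$ is denoted by $kI$. We first locate large partial sums at separated scales.

\begin{lemma}\label{lem:windows}
For each integer $C_3\geq1$, there are powers of two $Q_1,\ldots,Q_M$ and a constant $\alpha>0$ with the following property. Let $t$ be a power of two, let $y_s\in[-1,1]$ for $s\in\Z^r\cap[0,t)^r$, and write $y(J)=\sum_{s\in J}y_s$. Suppose that
\[\Lambda=\max_I|y(I)|\,|I|^{-1/2}\]
is sufficiently large, where $I$ runs over the dyadic subcubes. Then there are dyadic cubes $I_0\subset\cdots\subset I_M$ with side lengths $\ell_i=Q_i\ell_{i-1}$ such that $|I_0|\geq\alpha^2\Lambda^2$ and
\[|y(J_i)|\geq\alpha\Lambda|I_i|^{1/2},\qquad J_i=I_i\setminus(2C_3+1)I_{i-1}\qquad(1\leq i\leq M).\]
\end{lemma}

\begin{proof}
Let $I_M$ attain the maximum, and put $\alpha_M=1$. Suppose that $|y(I_i)|\geq\alpha_i\Lambda|I_i|^{1/2}$, which forces $|I_i|\geq\alpha_i^2\Lambda^2$. Let $Q_i$ be the least power of two with $(2C_3+1)^rQ_i^{-r/2}\leq\alpha_i/2$. As $\Lambda$ is large, we can divide $I_i$ into $Q_i^r$ equal dyadic cubes. One of these, which we call $I_{i-1}$, satisfies
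\[|y(I_{i-1})|\geq\alpha_{i-1}\Lambda|I_{i-1}|^{1/2},\qquad\alpha_{i-1}=\alpha_iQ_i^{-r/2}.\]
The set $I_i\setminus J_i$ consists of at most $(2C_3+1)^r$ of these cubes. By the definition of $\Lambda$, its sum is at most $\frac12\alpha_i\Lambda|I_i|^{1/2}$ in absolute value. Thus $|y(J_i)|\geq\frac12\alpha_i\Lambda|I_i|^{1/2}$, and we may take $\alpha=\alpha_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
We may assume that $t$ is large. Put $P=t^{(A+r+2)/\theta}$ and $S_J(x)=\sum_{s\in J}f(xe^{\zeta(s)})$. Fix an integer $k$ with $\e k>(A+r+2)/\theta$. For $J\subset(-t,t)^r$, we have
\begin{equation}\label{eqn:moment}
\int_XS_J^{2k}\,dx\ll|J|^k(\log t)^{2kr}.
\end{equation}
To see this, expand the power and apply Lemma \ref{lem:decouple} with $B=t^{2kr}$. As $f$ has mean zero, the tuples in which one point is at distance at least $C\log t$ from all the others contribute $O(1)$. Every other tuple splits into at most $k$ clusters of diameter $O(\log t)$, and counting these tuples gives \eqref{eqn:moment}.

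Let $C_3$ be a large constant, chosen below. Suppose that $|S_{[0,t)^r}(x)|>t^{r/2+\e}$. Lemma \ref{lem:windows} applies to $y_s=f(xe^{\zeta(s)})$ with $\Lambda>t^\e$, and gives a chain of cubes with $\ell_0\geq t^{\e/r}$. Let $s_0$ be the least corner of $I_0$. Then $xe^{\zeta(s_0)}$ lies in each of the sets
\[E_i=\{z\in X:|S_{J_i-s_0}(z)|\geq2t^{\e/2}|I_i|^{1/2}\}.\]
The chain is determined by $I_0$, so there are at most $2t^r$ chains. Right translates of $\psi$ are Hecke eigenfunctions. It therefore suffices to check the hypotheses of Theorem \ref{thm:sparse} for each chain, since the exceptional set then has mass at most $2t^rP^{-\theta}\ll t^{-A}$.

The Lipschitz norm of $S_{J_i-s_0}$ is at most $e^{C_4\ell_i}$, where $C_4$ does not depend on $C_3$. Put $\delta_i=e^{-C_4\ell_i}$ for $i\geq1$. Since $t^{\e/r}\leq\ell_i\leq t$, these scales lie between $\exp(-P^\theta)$ and $\delta_0=P^{-1}$, and $\delta_0\geq e^{-C_4\ell_0}$. On $E_i^{(\delta_i)}$, we have $|S_{J_i-s_0}|\geq t^{\e/2}|I_i|^{1/2}$.

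Fix a ball of radius $\rho_i=\delta_{i-1}^{C_0}$ in $X$. Its $L^1$-normalized indicator function has a majorant $F_0$ of integral $O(1)$ and Lipschitz norm at most
\[B=\exp((d+2)C_0C_4\ell_{i-1}).\]
Every point of $J_i-s_0$ has length at least $C_3\ell_{i-1}$. Choose $C_3$ so that $cC_3\geq C(2k)(d+2)C_0C_4$. Lemma \ref{lem:decouple} then separates $F_0$ from each term of $S_{J_i-s_0}^{2k}$. Since $B\geq t^{2kr}$, the bound \eqref{eqn:moment} gives
\[\int_XF_0\,S_{J_i-s_0}^{2k}\,dx\ll|I_i|^k(\log t)^{2kr}.\]
By Markov's inequality, the proportion of the ball occupied by $E_i^{(\delta_i)}$ is $O(t^{-\e k}(\log t)^{2kr})$. This is at most $P^{-1}$, which proves \eqref{eqn:sparse}.
\end{proof}

\section{Putting Everything Together}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
We may assume that $\lambda$ is large and that $a$ is real, with $\overline a=0$ and $\|a\|_{\Lip}\leq1$. Let $t$ be a power of two comparable to a small multiple of $\log\lambda$. By \eqref{eqn:lift} and \eqref{eqn:invariance},
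\[|\omega_\ph(a)|\leq\int_\Omega\int_X\bigg|\frac1{t^r}\sum_{s\in\Z^r\cap[0,t)^r}a(xe^{\zeta_\xi(s)},\xi)\bigg|\,|\ph_\xi(x)|^2\,dx\,d\xi+O(h^c).\]
For $\xi\in\Omega$, we have $|\zeta_\xi(s)|\asymp_\Omega|s|$, the function $a(\cdot,\xi)$ has mean zero, and $\ph_\xi$ is a multiple of a Hecke eigenfunction. Theorem \ref{thm:ergodic} with $A=r$ bounds the inner integral by $O(t^{-r/2+\e}\|\ph_\xi\|^2)$. The result follows because $\int\|\ph_\xi\|^2\,d\xi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $f$ has mean zero and $\lambda$ is large. Let $\beta_0:\R\to[0,1]$ be smooth, supported in $[\frac12,2]$, and equal to $1$ near $1$. Put $\beta(\xi)=\beta_0(|\xi|^2)$. The functional calculus for the Laplacian and \eqref{eqn:Op} give $\omega_\ph(\beta)=1+O(\sqrt h)$. Since $\omega_\ph$ is a probability measure, \eqref{eqn:marginal} yields
\[\mu_\ph(f)=\omega_\ph(f\beta)+O(\sqrt h\|f\|_{\Lip}).\]
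A nonzero element of $\pp$ has at least two distinct eigenvalues. The first bound thus follows from Theorem \ref{thm:phase} with $r=1$.

For the second bound, let $\mathsf p(\xi)$ be the discriminant of the characteristic polynomial of $\xi$. The eigenvalue $z$ of $\mathsf D_{\mathsf p}$ on $\ph$ satisfies $|z|\geq\eta'=\frac12\eta^{n(n-1)}$ for large $\lambda$. Let $\beta_1:\R\to[0,1]$ be smooth, supported in $[-\eta'/2,\eta'/2]$, and equal to $1$ near $0$. Then $\beta'=\beta\cdot\beta_1(\mathsf p)$ can be written as $a'(\mathsf p-z)$ with $a'$ bounded in each $C^k$-norm. Hence $\Op_h(\beta')=\Op_h(a')(\mathsf D_{\mathsf p}-z)+O_\eta(h)$, and $\omega_\ph(\beta')\ll_\eta\sqrt h$ by \eqref{eqn:Op}. We may therefore replace $\beta$ by $\beta-\beta'$. On the support of this function, $\xi$ has $n$ distinct eigenvalues, so Theorem \ref{thm:phase} applies with $r=n-1$.
\end{proof}

\appendix

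\section{Flattening Computations}\label{sec:appendix}

We prove Lemma \ref{lem:BG}. The argument is that of Bourgain and Gamburd, in the form developed in \cite{BdS16,BISG17}. We include it because we need measures supported in an arbitrary compact subset of $G$.

\subsection{Quoted Results}

Let $\mathcal N(S,\rho)$ be the least number of balls of radius $\rho$ that cover $S$. We use the following three theorems.

\begin{itemize}
\item \emph{The product theorem} of de Saxc\'e \cite{dS15}, in the form given by He and de Saxc\'e \cite[Theorem 1.2]{HdS21}. There is a neighbourhood $\mathcal U$ of $1\in G$ such that for every $\kappa'>0$, there is $\e'>0$ for which the following holds for small $\delta$. Suppose that $S\subset\mathcal U$ satisfies $\mathcal N(S,\delta)\leq\delta^{-d+\kappa'}$ and $\mathcal N(S,\rho)\geq\delta^{\e'}\rho^{-\kappa'}$ for all $\rho\geq\delta$. Suppose also that $S$ does not lie within distance $\delta^{\e'}$ of a proper closed connected subgroup. Then $\mathcal N(S^3,\delta)\geq\delta^{-\e'}\mathcal N(S,\delta)$.

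\item \emph{The Balog--Szemer\'edi--Gowers theorem} of Tao \cite[Theorem 5.4]{Tao08}. Let $E\subset G$ be nonempty, open, and bounded, with $\|1_E*1_E\|^2\geq Q^{-1}|E|^3$ for some $Q\geq2$. Then there are a $Q^{O(1)}$-approximate group $\mathcal H$ and $g\in G$ with $|\mathcal H|\leq Q^{O(1)}|E|$ and $|E\cap g\mathcal H|\geq Q^{-O(1)}|E|$. In particular, $\mathcal H$ is symmetric and $|\mathcal H^8|\leq Q^{O(1)}|E|$.

\item \emph{The mixing inequality} \cite[Theorem 5.1]{BISG17}. For compact $\Omega\subset G$, there is $c'>0$ such that
\[\|f*F\|^{16d}\ll_\Omega\|\beta'_\rho*F\|+\rho^{c'}\]
whenever $f,F\in L^2(G)$ have norm at most $1$, $F$ is supported in $\Omega$, and $0<\rho<1$. Here $\beta'_\rho$ is the $L^1$-normalized indicator function of the ball of radius $\rho$ about $1$ in a fixed matrix norm.
\end{itemize}

\subsection{Flattening}

Write $\beta_\delta=1_{B_\delta}/|B_\delta|$.

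\begin{lemma}\label{lem:flatten}
Given $\alpha,\kappa>0$, there is $\eta>0$ such that the following holds for every compact $\Omega\subset G$, once $\delta$ is small in terms of $\alpha,\kappa,\Omega$. If a probability measure $\sigma$ on $\Omega$ satisfies \eqref{eqn:nonconc} with $\eta$ in place of $\e_0$, and $\|\sigma*\beta_\delta\|\geq\delta^{-\alpha}$, then
\[\|\sigma*\sigma*\beta_\delta\|\leq\delta^\eta\|\sigma*\beta_\delta\|.\]
\end{lemma}

\begin{proof}
Put $f=\sigma*\beta_\delta$, $V=\|f\|^{-2}\leq\delta^{2\alpha}$, and $Q=\delta^{-2\eta}$. Suppose that the conclusion fails. Since $\sigma*\sigma*\beta_\delta\ll f*f*\beta_{C\delta}$ pointwise, we have $\|f*f\|\gg\delta^\eta\|f\|$.

The part of $f$ exceeding $Q/V$ has $L^1$-norm at most $1/Q$. The part not exceeding $1/(Q^2V)$ has $L^2$-norm at most $\|f\|/Q$. By Young's inequality, both parts contribute negligibly to $f*f$. The open set $E=\{f>1/(Q^2V)\}$ therefore satisfies $\|1_E*1_E\|^2\geq Q^{-O(1)}V^3$, and in particular $|E|\geq Q^{-O(1)}V$. Also $|EB_\delta|\ll Q^2V$, because $\sigma*\beta_{2\delta}\gg1/(Q^2V)$ on $EB_\delta$.

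Take $\mathcal H$ and $g$ from Tao's theorem. Choose $E_0\subset E\cap g\mathcal H$ of small fixed diameter with $|E_0|\geq Q^{-O(1)}V$, so that $S=E_0^{-1}E_0\subset\mathcal H^2\cap\mathcal U$. A maximal family of disjoint translates $E_0y$ with $y\in B_\delta$ has at most $|EB_\delta|/|E_0|\leq Q^{O(1)}$ members. Thus $B_\delta$ is covered by $Q^{O(1)}$ right translates of $S$, and
\[\mathcal N(S^3,\delta)\ll\delta^{-d}|\mathcal H^6B_\delta|\leq Q^{O(1)}\delta^{-d}V\leq Q^{O(1)}\mathcal N(S,\delta).\]
For small $\eta$, this also gives $\mathcal N(S,\delta)\leq\delta^{-d+\alpha}$.

On the other hand, $\int_{E_0}f\geq Q^{-O(1)}$, and $E_0$ lies in a left translate of $S$. By \eqref{eqn:nonconc}, we have $\mathcal N(S,\rho)\geq Q^{-O(1)}\rho^{-\kappa}$ for $\rho\geq\delta$, and $S\subset H^{(\rho)}$ is possible only if $\rho^\kappa\geq Q^{-O(1)}$. For small $\eta$, these statements contradict the product theorem with $\kappa'=\min\{\alpha,\kappa\}$. None of the exponents $O(1)$ depends on $\Omega$.
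\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:BG}]
The derivative of $\beta'_\rho$ has total variation $O(1/\rho)$, so $\|\beta'_\rho*F\|\ll\rho^{-1}\|F\|_{(-1)}$. Taking $\rho=\delta^{1/6}$ in the mixing inequality, we find $\alpha\in(0,\frac13)$, depending only on $\Omega$, such that
\begin{equation}\label{eqn:mixing}
\|f*F\|\ll\delta^{2\alpha}\|f\|\qquad(f\in L^2(G)).
\end{equation}
We also have $\|F-\beta_\delta*F\|\ll\delta\|F\|_{(1)}\leq\delta^{1/3}$. Take $\eta$ from Lemma \ref{lem:flatten}, and assume that $\e_0<\eta/3$.

The total mass of $\sigma$ is $O(\delta^{-\e_0})$, and the lemma is trivial if it is at most $\delta^{\e_0}$. Otherwise, let $\tilde\sigma$ be the associated probability measure, let $\check\sigma$ be the image of $\tilde\sigma$ under inversion, and put $\sigma_j=(\tilde\sigma*\check\sigma)^{*2^j}$. For bounded $j$, these measures have bounded support and inherit \eqref{eqn:nonconc} with $\eta$ in place of $\e_0$.

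Since $\|\sigma_0*\beta_\delta\|\ll\delta^{-d/2}$, repeated use of Lemma \ref{lem:flatten} gives $j\leq d/\eta$ with $\|\sigma_j*\beta_\delta\|\leq\delta^{-\alpha}$. By Jensen's inequality and \eqref{eqn:mixing},
\[\|\check\sigma*F\|^{2^{j+1}}\leq\|\sigma_j*F\|\leq\|\sigma_j*\beta_\delta*F\|+O(\delta^{1/3})\ll\delta^\alpha.\]
The norm to be estimated is therefore $O(\delta^{\alpha2^{-j-1}-\e_0})$, which is at most $\delta^{\e_0}$ for sufficiently small $\e_0$.
\end{proof}

\end{document}
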